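\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\tH}{\widetilde H}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\Op}{\mathcal{O}_\prec}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{\scshape Gaussian free field fluctuations for eigenvectors\\ of random band matrices}
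\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the mass profile of a single bulk eigenvector of a two-dimensional Gaussian band matrix, with band width an arbitrarily small power of its size, fluctuates as a Gaussian free field. In every dimension $d\ge2$ we obtain the optimal rate of quantum unique ergodicity on the scale of the band width, and joint Gaussian fluctuations for the overlaps of nearby eigenvectors, with the diffusive covariance predicted for disordered metals.
\end{abstract}

\section{Introduction}

To a first approximation, the stationary states of an electron in a weakly disordered metal look like eigenvectors of a mean-field random matrix and carry no trace of the geometry of the sample. The geometry is expected to return in their fluctuations. Using the supersymmetric $\sigma$-model, Fyodorov and Mirlin \cite{FM95} and Blanter and Mirlin \cite{BM97} computed the leading corrections to random matrix theory. For a sample of volume $V$ without time reversal symmetry and well separated points $x,y$, they found
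\begin{equation}\label{eq:BM}
V^2\,\E\big[|u_i(x)|^2|u_i(y)|^2\big]\approx 1+\mathcal{P}(x,y),
\end{equation}
where $\mathcal P$ is a multiple of the Green's function of the Laplacian with the zero mode removed \cite[Eq.~(17)]{BM97}. In the same picture the envelope of $|u_i|^2$ is governed by a free field. In two dimensions this field is logarithmically correlated, which is the origin of \emph{weak multifractality} \cite{FE95,Mir00}.

\emph{Random band matrices} are expected to be described by the same $\sigma$-model \cite{FM91}. They are $N\times N$ Hermitian matrices indexed by a $d$-dimensional discrete torus, with independent entries that vanish beyond a distance of order $W$. For $d=1$, delocalization and \emph{quantum unique ergodicity} (QUE) were proved for $W\ge N^{1/2+\varepsilon}$ by Yau and Yin \cite{YY25}. Erd\H{o}s and Riabov \cite{ER25} treated general entries and obtained the optimal rate in QUE. Ghosal and Remy \cite{GR26} reached $W^2/N\to\infty$ and described the mass profiles at $W^2\asymp N$.

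Less is known in higher dimensions. For $W\ge N^\varepsilon$, delocalization and QUE were established in \cite{DYYY25a} for $d=2$ and in \cite{DYYY25b} for $d\ge3$, after earlier work for $d\ge7$ \cite{XYYY24}. Lai and Yang \cite{LY26} proved delocalization in $d=2$ for $W\ge(\log N)^{1+\varepsilon}$. The QUE estimates of \cite{DYYY25a,DYYY25b} come from a second moment bound, and both the error and the exceptional probability are small powers of $N$. To our knowledge, neither the size nor the law of the fluctuations around QUE has been determined in any dimension $d\ge2$.

For Wigner matrices both questions are settled. The optimal bound on the overlaps $\av{u_i,Au_j}$, known as the \emph{Eigenstate Thermalization Hypothesis} (ETH), was proved in \cite{CES21}. Gaussian fluctuations of a diagonal overlap followed in \cite{BL22,CES22}. Benigni and Cipolloni \cite{BC22} then showed that all overlaps are jointly Gaussian, with a covariance proportional to $\Tr AB$ for traceless $A,B$. In particular the mass profile of a Wigner eigenvector fluctuates as white noise.

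In this article we answer both questions for the band matrices of \cite{DYYY25a,DYYY25b}. Cut the torus into $L^d$ cubes of side $W$, let $P_a$ be the projection on the cube $a$, and set $\varphi_{ij}(a)=W^{d/2}(L^d\av{u_i,P_au_j}-\delta_{ij})$. We prove that, for nearby bulk indices, these variables are asymptotically jointly Gaussian with
\begin{equation}\label{eq:introcov}
\E\,\varphi_{ij}(a)\varphi_{kl}(b)\approx\delta_{il}\delta_{jk}
\left[\frac{1+s}{(1-s)\big((1+s)^2-E^2s\big)}\right]_{ab}.
\end{equation}
Here $E$ is the energy, $s$ is the random walk defined by the variance profile, and the operator acts on functions of mean zero. The pole at $s=1$ gives \eqref{eq:BM}. For $d=2$ it gives the convergence of $\varphi_{ii}$ to the Gaussian free field, for any $W\ge N^\varepsilon$.

Our starting point is the mechanism of \cite{BC22}, which builds on \cite{BY17,MY22,CES22}. There, mixed moments of overlaps relax under random rotations of pairs $(u_i,u_j)$. Once the singular rates of these rotations are replaced by the weights $\eta/(N[(\lambda_i-\lambda_j)^2+\eta^2])$, the overlaps close into cycles $\Tr(\im G\,A_1\cdots\im G\,A_k)$, with $G$ the resolvent. Only cycles of length two survive, and this is Wick's rule. In \cite{BC22} the rotations come from an added Dyson Brownian motion, which is then removed by comparison. For a band matrix, that step would change the variance profile.

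We show instead that the band matrix itself is approximately invariant under the weighted rotations. The proof is one Gaussian integration by parts (Proposition~\ref{prop:rot}). As in \cite{XYYY24}, we split the covariance of the entries into that of the GUE and a remainder controlled by QUE. With optimal ETH, the remainder costs only $K/W^d$ when $K$ eigenvectors are mixed, while the known local laws evaluate the cycles as soon as $K\gg W^{d/2}$. These two ranges overlap. The argument needs no comparison step and no eigenvalue rigidity, so it applies to an eigenvector of prescribed index. We conclude by Stein's method, which was combined with infinitesimal rotations for Haar measure in \cite{Mec08}. For a static approach to eigenvalue statistics, see \cite{BH26}.

The required ETH is proved in Appendix~\ref{sec:ETH}. We use the characteristic flow, as in \cite{CEH23,ER25}, and close the estimates at two resolvents with operator norms of resolvent blocks, a device also used in \cite{LY26}.

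\section{Main result}

Fix $d\ge2$. For integers $W\ge 1$ and $L\ge3$ put
\[
w=W^d,\qquad n=L^d,\qquad N=nw .
\]
Partition $(\mathbb Z/WL\mathbb Z)^d$ into cubes $[a]$ of side $W$, indexed by $a\in\Lambda=(\mathbb Z/L\mathbb Z)^d$, and let $P_a$ be the coordinate projection on $[a]$. Let $s_{ab}=(2d+1)^{-1}\mathbf 1(|a-b|_1\le1)$, with the periodic distance.

\begin{ass}\label{ass}
The matrix $H=H^*$ has centered Gaussian entries, independent up to symmetry, real on the diagonal and circularly symmetric complex off the diagonal. Their variances are $\E|H_{xy}|^2=s_{ab}/w$ for $x\in[a]$, $y\in[b]$. Moreover $W\ge N^{\mathfrak c}$ for a fixed $\mathfrak c>0$.
\end{ass}

The eigenvalues $\lambda_1<\dots<\lambda_N$ are almost surely simple. We multiply the normalized eigenvectors $u_i$ by independent uniform phases, and define
\begin{equation}
B_a:=nP_a-1,\qquad \beta_a:=\sqrt w\,B_a,\qquad \varphi_{ij}(a):=u_i^*\beta_au_j .
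\end{equation}
Thus the average of $N|u_i(x)|^2$ over $[a]$ is $1+w^{-1/2}\varphi_{ii}(a)$. The eigenvalues of $s$ are $\hat s(\omega)=(1+2\sum_r\cos\omega_r)/(2d+1)$, with $\omega\in\frac{2\pi}L\Lambda$. For $|E|<2$ let
\begin{equation}\label{eq:C}
C_{ab}:=\frac1n\sum_{\omega\ne0}c_E(\hat s(\omega))\,e^{\ii\omega\cdot(a-b)},\qquad
c_E(x):=\frac{1+x}{(1-x)\big((1+x)^2-E^2x\big)} .
\end{equation}
Let $Z$ be the centered Gaussian field with $Z_{ji}(a)=\overline{Z_{ij}(a)}$ and
\[
\E\, Z_{ij}(a)Z_{kl}(b)=\delta_{il}\delta_{jk}C_{ab}.
\]
For a set $\cI$ of indices, a \emph{test function} is a deterministic family $f^{ij}(a)=\overline{f^{ji}(a)}$, with $i,j\in\cI$ and $a\in\Lambda$. We write $\|f\|=\sum|f^{ij}(a)|$ and $\varphi(f)=\sum f^{ij}(a)\varphi_{ij}(a)\in\mathbb R$, and similarly $Z(f)$.

\begin{thm}\label{thm:main}
Let $H$ satisfy Assumption~\ref{ass}. Fix $\kappa,\varepsilon>0$, $\gamma\in(0,1/4]$ and $r,\ell\in\mathbb N$. Let $\cI$ be a deterministic set of at most $r$ indices, of diameter at most $w^{1-2\gamma}$, and suppose that $E:=\E\lambda_{\min\cI}$ satisfies $|E|\le2-\kappa$. For $N$ large enough, depending only on the fixed parameters, the following bounds hold. For all $i_t,j_t\in\cI$ and $a_t\in\Lambda$,
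\begin{equation}\label{eq:moments}
\Big|\E\prod_{t=1}^\ell\varphi_{i_tj_t}(a_t)-\E\prod_{t=1}^\ell Z_{i_tj_t}(a_t)\Big|\le N^\varepsilon w^{-\gamma}.
\end{equation}
For every test function $f$,
\begin{equation}\label{eq:char}
\big|\E e^{\ii\varphi(f)}-\E e^{\ii Z(f)}\big|\le N^\varepsilon w^{-\gamma}(1+\|f\|)^3 .
\end{equation}
\end{thm}

The \emph{Gaussian free field} on $\mathbb T^d=(\mathbb R/\mathbb Z)^d$ is the centered Gaussian distribution of spatial mean zero with covariance $(-\Delta)^{-1}$.

\begin{cor}\label{cor:GFF}
Under Assumption~\ref{ass}, let $L\to\infty$ and $i/N\to\alpha\in(0,1)$, and let $E_\alpha$ be the $\alpha$-quantile of the semicircle law. If $d\ge3$, assume also that $L^{d-2}\le w^{1/7}$. Then, in law in the Sobolev space $H^{-t}(\mathbb T^d)$ for every $t>d/2$,
\[
\Big(x\mapsto L^{\frac{d-2}2}\varphi_{ii}(\lfloor Lx\rfloor)\Big)\ \Longrightarrow\ \sqrt{\frac{2(2d+1)}{4-E_\alpha^2}}\ \mathrm{GFF}.
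\]
For finitely many distinct indices within distance $w^{1/2}$ of each other, the convergence is joint and the limits are independent.
\end{cor}

The a priori bound behind these results is of independent interest.

\begin{thm}\label{thm:ETH}
Under Assumption~\ref{ass}, fix $\kappa,\varepsilon,D>0$. For large $N$, with probability at least $1-N^{-D}$,
\[
\big|n\av{u_i,P_au_j}-\delta_{ij}\big|\le N^\varepsilon W^{-d/2}
\]
for all $a\in\Lambda$ and all $i,j$ with $|\lambda_i|,|\lambda_j|\le2-\kappa$ and $|\lambda_i-\lambda_j|\le N^{-\varepsilon}/n$.
\end{thm}

Since $C_{aa}$ is bounded below, Theorem~\ref{thm:main} shows that the exponent $d/2$ is optimal. In $d=2$, Corollary~\ref{cor:GFF} needs no further condition on $W$, and Theorem~\ref{thm:main} covers energy separations up to the Thouless energy $L^{-2}$, except for an arbitrarily small power of $N$. For $d\ge3$ we do not obtain the macroscopic limit for all $W\ge N^{\mathfrak c}$; in that generality we get the lattice limit in (iii) below.

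\begin{rmk}[Consequences of Theorem~\ref{thm:main}]
Take $\cI=\{i\}$ and $\gamma=1/4$. Translation invariance and $\sum_aB_a=0$ give $\E\varphi_{ii}(a)=0$. The law of $H$ is also invariant under block diagonal unitary conjugations.
\begin{itemize}
\item[(i)] For $x\in[a]$, $y\in[b]$ and $a\ne b$ we obtain the prediction \eqref{eq:BM}, in the form
\[
N^2\,\E|u_i(x)|^2|u_i(y)|^2=1+C_{ab}/w+\mathcal O(N^\varepsilon w^{-5/4}).
\]
\item[(ii)] Given its norm, $P_au_i$ is uniform on a sphere of $\mathbb C^w$. Hence the inverse participation ratio satisfies
\[
N\,\E\sum_x|u_i(x)|^4=2+2(C_{aa}-1)/w+\mathcal O(N^\varepsilon w^{-5/4}).
\]
For $d=2$ we have $C_{aa}=\frac{5\log L}{\pi(4-E^2)}+\mathcal O(1)$, which is the logarithmic correction of \cite{FM95}.
\item[(iii)] Let $d\ge3$, $L\to\infty$ and $i/N\to\alpha\in(0,1)$. The finite-dimensional marginals of $\varphi_{ii}$ converge to those of the stationary Gaussian field on $\mathbb Z^d$ with spectral density $c_{E_\alpha}(\hat s(\omega))$.
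\end{itemize}
\end{rmk}

\section{Local Rotation Invariance}

We write $X\prec Y$, or $X=\Op(Y)$, if $\mathbb P(|X|>N^\varepsilon Y)\le N^{-D}$ for all fixed $\varepsilon,D>0$ and large $N$. Whenever we take expectations of such bounds, the variables have moments bounded by powers of $N$, so the exceptional events are negligible. A point $z$ is \emph{in the bulk} if $|\re z|\le2-\kappa'$, and statements about the bulk are made for every fixed $\kappa'>0$. Let $\av X=N^{-1}\Tr X$, and let $\|X\|$ and $\|X\|_2$ be the operator and Hilbert--Schmidt norms. Let $G=G(z)=(H-z)^{-1}$, and let $m=m(z)$ be the Stieltjes transform of the semicircle law. The symbol $G^\sharp$ stands for $G$ or $G^*$.

Write $\Av$ for the probability average $n^{-1}\sum_{a,b}s_{ab}(\cdot)$ over the pair $(a,b)$. Since $nP_a=1+B_a$ and $\sum_aB_a=0$, for deterministic matrices we have
\begin{equation}\label{eq:cov}
\cS[X]:=\E[HXH]=\av X+\Av\av{B_bX}B_a,\qquad
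N\,\E[\Tr(HX)H]=X+\Av B_aXB_b .
\end{equation}
In each formula we call the first term the \emph{mean-field part} and the second the \emph{band part}. We also have
\begin{equation}\label{eq:QV}
\E|\Tr HX_1X_2|^2=\frac1w\sum_{a,b}s_{ab}\|P_aX_1X_2P_b\|_2^2\le\frac1w\max_a\|P_aX_1\|^2\,\|X_2\|_2^2 .
\end{equation}
Let $\tH$ be an independent copy of $H$, with expectation $\tE$, and let $\partial$ be the derivative in the direction $\tH$. For a Lipschitz matrix valued function $X$ of $H$, Gaussian integration by parts reads
\begin{equation}\label{eq:IBP}
\E\Tr(HX)=\E\tE\Tr(\tH\,\partial X).
\end{equation}

\subsection{A priori bounds}

We use the following known estimates. They are, in order, the block averaged local law, the quantum diffusion estimate and the $G$-loop bound. The last one is stated in the references along a matrix Brownian motion, whose resolvent has the law of a rescaled $G(z)$.

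\begin{thm}[\cite{DYYY25a} for $d=2$, \cite{DYYY25b} for $d\ge3$]\label{thm:input}
Fix $\varepsilon>0$ and $k\in\mathbb N$. Let $z$ be in the bulk with $N^{-1+\varepsilon}\le\im z\le1$, and put $\Psi=w^{-1}+(N\im z)^{-1}$. Uniformly in $z$ and in the block indices,
\begin{align}
w^{-1}\Tr GP_a&=m+\Op(\Psi),\label{eq:in1}\\
w^{-1}\Tr GP_aG^\sharp P_b&=\big(\xi(1-\xi s)^{-1}\big)_{ab}+\Op(w\Psi^2),\label{eq:in2}\\
w^{-k}\Tr G^{\sharp_1}P_{a_1}\cdots G^{\sharp_k}P_{a_k}&\prec\Psi^{k-1}.\label{eq:in3}
\end{align}
In \eqref{eq:in2}, $\xi=m^2$ if $G^\sharp=G$, and $\xi=|m|^2$ if $G^\sharp=G^*$.
\end{thm}

By a net argument, these bounds and all resolvent bounds below hold simultaneously in the spectral parameters. We may therefore use them at random points. Subtracting averages over the blocks in \eqref{eq:in1} and \eqref{eq:in2} gives
\begin{equation}\label{eq:traceless}
\av{B_aG}\prec\Psi,\qquad
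\frac w{N^2}\Tr GB_aG^\sharp B_b=\frac1n\sum_{\omega\ne0}\frac{\xi\cos(\omega\cdot(a-b))}{1-\xi\hat s(\omega)}+\Op(w\Psi^2).
\end{equation}
Since $\hat s\ge-1+\frac2{2d+1}$, for $|\xi|\le1$ and $\omega\neq0$ we have
\begin{equation}\label{eq:symbol}
|1-\xi\hat s(\omega)|\gtrsim1-\hat s(\omega)\gtrsim L^{-2},\qquad \frac1n\sum_{\omega\ne0}\frac1{1-\hat s(\omega)}\lesssim\log L .
\end{equation}
In particular the main term in \eqref{eq:traceless} is $\Op(1)$.

By \eqref{eq:in3}, $\Tr(P_a\im G\,P_a)^k\prec w^k\Psi^{k-1}$ for every $k$, so $\|P_a\im G\,P_a\|\prec w\Psi$. Put $\Pi(x,y)=\mathbf 1(|H-x|\le y)$ for $y<1$, and $\Pi(x,y)=1$ for $y\ge1$. For $y<1$ we have $\Pi(x,y)\le2y\im G(x+\ii y)$. Hence, for $x$ in the bulk and all $y\ge1/N$,
\begin{equation}\label{eq:proj}
\Tr P_a\Pi(x,y)\prec wy,\qquad \Tr\Pi(x,y)\prec Ny,\qquad \|P_a\Pi(x,y)P_a\|\prec y+1/n .
\end{equation}
Summing over the scales $y'=y,2y,4y,\dots$, up to the first one that is at least $1$, we get
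\begin{equation}\label{eq:dyadic}
|G(x+\ii y)|\lesssim\sum_{y'}\frac{\Pi(x,y')}{y'},\qquad\text{and so}\qquad \big\|P_a|G|P_a\big\|\prec w\Psi .
\end{equation}

We need ETH in a weighted form. Let $\Omega_x:=(1+N|H-x|)^{-1}$. By \eqref{eq:proj}, $\Tr\Omega_x\prec1$ in the bulk.

\begin{prop}\label{prop:ETH}
Fix $\varepsilon>0$. Simultaneously for all $a$ and all real $x_1,x_2$ in the bulk with $|x_1-x_2|\le N^{-\varepsilon}/n$,
\[
\Tr\big(\Omega_{x_1}\beta_a\Omega_{x_2}\beta_a\big)\prec1 .
\]
\end{prop}

The proof is in Appendix~\ref{sec:ETH} and uses only the bounds above. The choice $x_1=\lambda_i$, $x_2=\lambda_j$ gives Theorem~\ref{thm:ETH}.

From now on $\cI,E,\gamma$ are as in Theorem~\ref{thm:main}, and $\cI'=\cI\cup(\cI-1)\cup(\cI+1)$. With very high probability every bulk interval of length $N^{-1+\varepsilon}$ contains an eigenvalue. Otherwise \eqref{eq:proj} would give $\av{\im G}\prec N^{-\varepsilon/2}$ at height $N^{-1+\varepsilon/2}$ above its center, contradicting \eqref{eq:in1}. Also, each eigenvalue is an $\mathcal O(w^{-1/2})$-Lipschitz function of independent standard Gaussians. By Gaussian concentration it follows that
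\begin{equation}\label{eq:location}
|\lambda_p-\lambda_q|\prec w^{1-2\gamma}/N,\qquad |\lambda_p-E|\prec w^{-\gamma},\qquad p,q\in\cI' .
\end{equation}

\subsection{Limiting covariance}

We will mix $K$ eigenvectors. For $i\in\cI$ define
\begin{equation}\label{eq:defpsi}
K=w^{1-\gamma},\quad\eta=\frac KN,\quad\mu=\frac{\sqrt{4-E^2}}2,\quad G_i=G(\lambda_i+\ii\eta),\quad\psi_i=\frac{\im G_i}{N\mu}.
\end{equation}
Up to normalization, the eigenvalues of $\psi_i$ are the weights of \cite{BC22}. Note that $K/w=n\eta=w^{-\gamma}$ and $\sqrt w/K\le w^{-\gamma}$. The next lemma says that only cycles of length two matter, and evaluates them.

\begin{lem}\label{lem:cycles}
For $i,j\in\cI$ and $a,b\in\Lambda$, each of the quantities
\[
\Tr\psi_i-1,\qquad\av{\beta_aG_i},\qquad\|\psi_i^{1/2}\beta_a\psi_j^{1/2}\|,\qquad\Tr(\psi_i\beta_a\psi_j\beta_b)-C_{ab}
\]
is $\Op(w^{-\gamma})$.
\end{lem}

\begin{proof}
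Here $\Psi\lesssim1/K$. By \eqref{eq:location}, $m:=m(\lambda_i+\ii\eta)=m_E+\Op(w^{-\gamma})$, where $m_E=-E/2+\ii\mu$. The first two bounds now follow from \eqref{eq:in1} and \eqref{eq:traceless}. The third follows from $\|\psi_i\|\lesssim1/K$ and $n\|P_a\psi_iP_a\|\prec1/K$.

For the last one, take first $j=i$. By \eqref{eq:traceless},
\[
\Tr(\psi_i\beta_a\psi_i\beta_b)=\frac1{2\mu^2n}\sum_{\omega\ne0}\Big[\frac{|m|^2}{1-|m|^2\hat s(\omega)}-\re\frac{m^2}{1-m^2\hat s(\omega)}\Big]\cos(\omega\cdot(a-b))+\Op\Big(\frac w{K^2}\Big).
\]
Since $1-|m|^2\lesssim\eta$, \eqref{eq:symbol} shows that replacing $|m|^2$ by $1$ costs $\mathcal O(\eta L^2\log L)=\Op(w^{-\gamma})$. We used $L^2\le n$ here. Next, $|1-m_E^2x|^2=(1+x)^2-E^2x$ is bounded below on the range of $\hat s$, so replacing $m^2$ by $m_E^2$ costs $\Op(w^{-\gamma})$. Finally,
\[
\frac1{1-x}-\re\frac{m_E^2}{1-m_E^2x}=\frac1{1-x}-\frac{1-x-2\mu^2}{(1-x)^2+4\mu^2x}=2\mu^2c_E(x).
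\]
For $j\ne i$, write $\psi_j=\psi_i^{1/2}(1+X)\psi_i^{1/2}$. By \eqref{eq:location}, $\|X\|\prec w^{1-2\gamma}/K=w^{-\gamma}$. The claim follows from the case $j=i$, the Cauchy--Schwarz inequality and $C_{aa}\prec1$.
\end{proof}

\subsection{Level repulsion}

Derivatives of eigenvectors contain inverse gaps, of which we will need one moment. Let $\Delta_p=\lambda_{p+1}-\lambda_p$ and $\varrho=N^{-2}$. Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{lem}\label{lem:gap}
For $p\in\cI\cup(\cI-1)$ we have $\E[(\Delta_p+\varrho)^{-1}]\prec N$. In particular, $\mathbb P(\Delta_p\le2\varrho)\prec1/N$.
\end{lem}

\begin{proof}
Let $g(x)=\chi(Nx)\,x_+/(x_++\varrho)$, so that $0\le g\le1$ and $g'\ge-CN$. We apply \eqref{eq:IBP} to $X=g(H-\lambda_p)$, which is $N^C$-Lipschitz in $H$. Put $x_l=\lambda_l-\lambda_p$ and write matrix entries in the eigenbasis of $H$. First order perturbation theory gives
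\begin{equation}\label{eq:gapdiv}
N\tE\Tr(\tH\partial X)=\sum_{k\ne l}\Gamma_{kl}\frac{g(x_k)-g(x_l)}{x_k-x_l}+\sum_{l\ne p}g'(x_l)\big(\Gamma_{ll}-\Av(B_a)_{lp}(B_b)_{pl}\big),
\end{equation}
where $\Gamma_{kl}=N\tE|\tH_{kl}|^2=\Av(nP_a)_{kk}(nP_b)_{ll}$. The matrix $\Gamma$ is symmetric. Since $\Av nP_b=1$, we have $0\le\Gamma_{kl}\le\max_a(nP_a)_{kk}$.

A term of \eqref{eq:gapdiv} vanishes unless one of its indices lies in $\mathcal J=\{k:0<x_k\le2/N\}$, and $|\mathcal J|\prec1$ by \eqref{eq:proj}. By Theorem~\ref{thm:ETH}, the following hold with very high probability: $\Gamma_{kl}\le2$ for $k\in\mathcal J$ and all $l$; the last bracket in \eqref{eq:gapdiv} lies in $[0,2]$ for $l\in\mathcal J$; and $\Gamma_{p,p+1}\ge1/2$.

For $k\in\mathcal J$ the difference quotient is at least $-CN/(1+N|x_l|)$. The negative terms therefore add up to at least $-CN|\mathcal J|\Tr\Omega_{\lambda_p}=\Op(N)$. The two terms with $\{k,l\}=\{p,p+1\}$ contribute at least $g(\Delta_p)/\Delta_p\ge(\Delta_p+\varrho)^{-1}-N$. Since $\Tr HX\prec1$, the claim follows from \eqref{eq:IBP}.
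\end{proof}

\subsection{Analysis of the weighted rotations}

Fix a test function $f$ and put $A^{pq}=\sum_af^{pq}(a)\beta_a$, so that
\[
\Phi:=\varphi(f)=\sum_{p,q\in\cI}u_p^*A^{pq}u_q .
\]
We take either $h$ a fixed polynomial and $\|f\|\lesssim1$, or $h(x)=\zeta e^{\ii tx}$ with $|\zeta|\le 1$, $t\in[0,1]$ and $\|f\|\le N$. Both classes are closed under differentiation, and in both $h(\Phi)\prec1$. Define
\[
\Xi=\prod_{p\in\cI\cup(\cI-1)}\big(1-\chi(\Delta_p/\varrho)\big),\qquad F=\Xi\,h(\Phi),\quad F'=\Xi\,h'(\Phi),\quad F''=\Xi\,h''(\Phi).
\]
The main step of the proof is the following identity. It states that $u_i$ obeys the integration by parts formula of a Gaussian vector with covariance $\psi_i$.

\begin{prop}\label{prop:rot}
Let $i,j,k\in\cI$ and $c,c'\in\Lambda$, and let $Y=\beta_c$ or $Y=\beta_c\psi_j\beta_{c'}$. Then
\[
\E[F\,u_k^*Yu_i]=\delta_{ki}\,\E[F\Tr\psi_iY]+\sum_{q\in\cI}\E\big[F'\,u_k^*Y\psi_iA^{iq}u_q\big]+\Op\big(w^{-\gamma}(1+\|f\|)\big).
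\]
\end{prop}

We first collect the bounds used for the error terms. For $p\in\cI$ let
\[
R_p=\sum_{l\ne p}\frac{u_lu_l^*}{\lambda_p-\lambda_l},\qquad J_p=\re G_p,
\]
and put $\fg=1+\sum_{p\in\cI\cup(\cI-1)}(N\Delta_p)^{-1}$. Let $\Omega=\sum_{p\in\cI'}\Omega_{\lambda_p}$ and $\|X\|_\Omega=\|\Omega^{-1/2}X\Omega^{-1/2}\|$. Comparing eigenvalues, we find for $p\in\cI$ and $q,q'\in\cI'$ that
\begin{equation}\label{eq:norms}
\|u_qu_{q'}^*\|_\Omega+\|\psi_p\|_\Omega\lesssim1,\qquad
\|G_p\|_\Omega+\|J_p\|_\Omega+\eta\|G_p^2\|_\Omega\lesssim N,\qquad
\|R_p\|_\Omega\le N\fg .
\end{equation}

\begin{lem}\label{lem:traces}
For fixed $\ell\ge2$, simultaneously for all block indices and all matrices $X_1,\dots,X_\ell$,
\begin{equation}\label{eq:chain}
\Tr(\beta_{a_1}X_1\cdots\beta_{a_\ell}X_\ell)\prec\prod_{t=1}^\ell\|X_t\|_\Omega .
\end{equation}
Moreover, for $i,j\in\cI$,
\begin{equation}\label{eq:single}
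u_j^*\beta_au_i\prec1,\qquad\Tr\beta_aG_i\prec N,\qquad\Tr\beta_aR_i\prec N\fg,\qquad\Tr\beta_aJ_iG_j^\sharp\prec N^2w^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
By Proposition~\ref{prop:ETH} and \eqref{eq:location}, $\|\Omega^{1/2}\beta_a\Omega^{1/2}\|_2\prec1$. This gives \eqref{eq:chain} and the first bound in \eqref{eq:single}. The second is in Lemma~\ref{lem:cycles}. For the other two we use
\[
u_l^*\beta_au_l\prec1\quad\text{if }|\lambda_l|\le2-\kappa/2,\qquad\qquad \sum_{l=1}^N|u_l^*\beta_au_l|\le2N\sqrt w .
\]
Let $\eta'=w^{3/4}/N\le w^{-1/4}$ and $J'=\re G(\lambda_i+\ii\eta')$. Then $\Tr\beta_aJ'\prec N$ by \eqref{eq:traceless}. The eigenvalue of $R_i+J'$ on $u_i$ is zero. On $u_l$, $l\neq i$, its modulus is at most $\min(t^{-1},\eta'^2t^{-3})$, where $t=|\lambda_l-\lambda_i|$. Splitting the sum at $|\lambda_l|=2-\kappa/2$, we get
\[
\Tr\beta_a(R_i+J')\prec N\fg\Tr\Omega+\eta'^2N\sqrt w\prec N\fg .
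\]
The same splitting gives $\Tr\beta_aJ_iG_j^\sharp\prec\|G_i\|_2\|G_j\|_2+N\sqrt w\prec N^2/K+N\sqrt w$, which is $\mathcal O(N^2w^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rot}]
We apply \eqref{eq:IBP} to the average, over the eigenvector phases, of
\[
X=F\,u_iu_k^*\,YJ_i .
\]
This average depends only on $H$, and it is $N^C$-Lipschitz because of the cutoff $\Xi$. It can be differentiated using any smooth local choice of eigenvectors. We use the choice for which $\partial u_p=R_p\tH u_p$ at the point under consideration. Also,
\begin{equation}\label{eq:dG}
\partial\lambda_p=u_p^*\tH u_p,\qquad\partial G_p^\sharp=-G_p^\sharp\tH G_p^\sharp+(u_p^*\tH u_p)(G_p^\sharp)^2 .
\end{equation}
Since $J_iu_i=0$, we have $\Tr HX=0$. With $\nu=\eta/(N\mu)$, \eqref{eq:IBP} thus becomes
\begin{equation}\label{eq:five}
0=\E\big[\nu N\,\tE\Tr(\tH\partial X)\big]=\E[T_1+\dots+T_5].
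\end{equation}
Here $T_1,\dots,T_5$ come from differentiating $u_i$, $J_i$, $u_k^*$, $F$ and $Y$, in this order. They vanish unless all the gaps in $\Xi$ are at least $\varrho$, and we work on that event. By Lemma~\ref{lem:gap}, the expectation of $\fg$ on that event is $\Op(1)$.

We evaluate each term with \eqref{eq:cov}, in the form
\[
N\tE[\tH M\tH]=\Tr M+w^{-1}\Av\Tr(\beta_bM)\beta_a,\qquad N\tE[\Tr(\tH M)\tH]=M+w^{-1}\Av\beta_aM\beta_b,
\]
and we bound errors with \eqref{eq:norms}--\eqref{eq:single}. The gain in the band parts is $\nu N^2/w\asymp K/w=w^{-\gamma}$. In the mean-field parts the singular denominators cancel, because
\begin{equation}\label{eq:cancel}
\nu J_i=(H-\lambda_i)\psi_i,\qquad\nu J_iR_i=-\psi_i+\frac{u_iu_i^*}{K\mu}.
\end{equation}

\emph{Derivative of $u_i$.} The mean-field part of $u_k^*YJ_i\tH R_i\tH u_i$ contains the factor $J_iu_i=0$. Hence
\[
T_1=F\frac\nu w\Av\Tr(\beta_bR_i)\,u_k^*YJ_i\beta_au_i\prec w^{-\gamma}\fg .
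\]

\emph{Derivative of $J_i$.} Here $T_2=F\nu N\tE[u_k^*Y(\partial J_i)\tH u_i]$. By \eqref{eq:dG} and $G_iu_i=\ii u_i/\eta$, its mean-field part is
\[
F\nu\Big(\frac{\im\Tr G_i}\eta-\frac1{\eta^2}\Big)u_k^*Yu_i=F\Big(\Tr\psi_i-\frac1{K\mu}\Big)u_k^*Yu_i .
\]
Its band part is $F$ times a bounded combination of the terms
\[
\frac\nu w\Tr(\beta_bG_i^\sharp)\,u_k^*YG_i^\sharp\beta_au_i\prec w^{-\gamma},\qquad
\frac\nu w(u_i^*\beta_bu_i)\,u_k^*Y(G_i^\sharp)^2\beta_au_i\prec\frac1w .
\]
By Lemma~\ref{lem:cycles}, $T_2=F\,u_k^*Yu_i+\Op(w^{-\gamma})$.

\emph{Derivative of $u_k^*$.} Contracting $u_k^*\tH R_kYJ_i\tH u_i$ and using \eqref{eq:cancel}, we get
\begin{align*}
T_3&=F\Big(\delta_{ki}\,\nu\Tr(R_iYJ_i)+\frac\nu w\Av(u_k^*\beta_au_i)\Tr(\beta_bR_kYJ_i)\Big)\\
&=-\delta_{ki}F\Tr\psi_iY+\Op(w^{-\gamma}\fg).
\end{align*}

\emph{Derivative of $F$.} We have $\partial F=\Tr(\tH\Upsilon)$, with
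\[
\Upsilon=F'\sum_{p,q\in\cI}\big(R_pA^{pq}u_qu_p^*+u_qu_p^*A^{pq}R_q\big)+h(\Phi)\sum_{p\in\cI'}\frac{\partial\Xi}{\partial\lambda_p}u_pu_p^* .
\]
The derivatives of $\Xi$ are $\mathcal O(1/\varrho)$, and they vanish unless one of its gaps is at most $2\varrho$. So they are $\mathcal O(N\fg)$, and $\|\Upsilon\|_\Omega\prec N\fg(1+\|f\|)$. The band part of $T_4$ is therefore
\[
\frac\nu w\Av u_k^*YJ_i\beta_a\Upsilon\beta_bu_i\prec w^{-\gamma}\fg(1+\|f\|).
\]
The mean-field part is $\nu u_k^*YJ_i\Upsilon u_i$. The last sum in $\Upsilon$ does not contribute to it, since $J_iu_pu_p^*u_i=0$ for all $p$. We have $R_iu_i=0$, and $R_qu_i=u_i/(\lambda_q-\lambda_i)$ for $q\ne i$. By \eqref{eq:cancel}, the mean-field part equals
\[
F'\sum_q u_k^*Y\Big(-\psi_i+\frac{u_iu_i^*}{K\mu}\Big)A^{iq}u_q+F'\sum_p\sum_{q\ne i}(u_k^*Y\psi_iu_q)(u_p^*A^{pq}u_i).
\]
As $u_q$ is an eigenvector of $\psi_i$ with eigenvalue $\mathcal O(1/K)$, we obtain
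\[
T_4=-F'\sum_qu_k^*Y\psi_iA^{iq}u_q+\Op\big(w^{-\gamma}\fg(1+\|f\|)\big).
\]

\emph{Derivative of $Y$.} This term is present only for $Y=\beta_c\psi_j\beta_{c'}$. It is $F$ times a bounded combination of the expressions $\nu\tE[u_k^*\beta_c(\partial G_j^\sharp)\beta_{c'}J_i\tH u_i]$. The first term of $\partial G_j^\sharp$ in \eqref{eq:dG} gives
\[
\frac\nu N\Tr(G_j^\sharp\beta_{c'}J_i)\,u_k^*\beta_cG_j^\sharp u_i\prec w^{-1/2},\qquad
\frac\nu{Nw}\Av\Tr(\beta_bG_j^\sharp\beta_{c'}J_i)\,u_k^*\beta_cG_j^\sharp\beta_au_i\prec w^{-\gamma}.
\]
In the first bound we used $|u_k^*\beta_cG_j^\sharp u_i|\le|u_k^*\beta_cu_i|/\eta$. The second term of $\partial G_j^\sharp$ has mean-field part zero, since $J_iu_ju_j^*u_i=0$. Its band part is
\[
\frac\nu{Nw}\Av(u_j^*\beta_bu_i)\,u_k^*\beta_c(G_j^\sharp)^2\beta_{c'}J_i\beta_au_j\prec\frac1w .
\]
Thus $T_5\prec w^{-\gamma}$. Inserting the five estimates in \eqref{eq:five} proves the proposition.
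\end{proof}

It remains to deduce the main results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:rot}, extended by linearity in $Y$, to each term $u_k^*A^{ki}u_i$ of $\Phi$. By Lemma~\ref{lem:cycles}, $\Tr\psi_iA^{ii}\prec w^{-\gamma}\|f\|$. With $\mathcal E=w^{-\gamma}(1+\|f\|)^3$, this gives
\[
\E[F\Phi]=\sum_{k,i,q}\E\big[F'\,u_k^*A^{ki}\psi_iA^{iq}u_q\big]+\Op(\mathcal E).
\]
Apply the proposition again, with $h'$ in place of $h$ and $Y=A^{ki}\psi_iA^{iq}$:
\[
\E[F\Phi]=\sum_{i,q}\E\big[F'\Tr(\psi_qA^{qi}\psi_iA^{iq})\big]+\sum_{k,i,q,p}\E\big[F''\,u_k^*A^{ki}\psi_iA^{iq}\psi_qA^{qp}u_p\big]+\Op(\mathcal E).
\]
The second sum is $\Op(\mathcal E)$. Indeed, $\|\psi_i^{1/2}A^{iq}\psi_q^{1/2}\|\prec w^{-\gamma}\|f\|$ by Lemma~\ref{lem:cycles}, and the two remaining vectors have norm $\Op(\|f\|)$ by \eqref{eq:chain}. By Lemma~\ref{lem:cycles} again, the traces in the first sum add up to $\sigma^2+\Op(\mathcal E)$, where
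\[
\sigma^2=\sum_{i,q}\sum_{a,b}f^{qi}(a)C_{ab}f^{iq}(b)=\E Z(f)^2\prec\|f\|^2 .
\]
Lemma~\ref{lem:gap} gives $\mathbb P(\Xi\ne1)\prec1/N$, and $\Phi\prec\|f\|$. We may therefore remove the cutoff:
\begin{equation}\label{eq:stein}
\E[\Phi\,h(\Phi)]=\sigma^2\,\E[h'(\Phi)]+\Op(\mathcal E).
\end{equation}

For monomials $h$ and $\|f\|\lesssim1$, \eqref{eq:stein} is the recursion for Gaussian moments. It gives $\E\Phi^\ell=\E Z(f)^\ell+\Op(w^{-\gamma})$. The real and imaginary parts of $\varphi_{ij}(a)$ are of the form $\varphi(f)$ with $\|f\|\le1$, so \eqref{eq:moments} follows by polarization.

In \eqref{eq:char} we may assume $\|f\|\le N$. Let $v(t)=\E e^{\ii t\Phi}$. By \eqref{eq:stein}, $v'(t)=-t\sigma^2v(t)+\Op(\mathcal E)$ uniformly on $[0,1]$. Multiplying by $e^{-(1-t^2)\sigma^2/2}\le1$ and integrating gives $v(1)=e^{-\sigma^2/2}+\Op(\mathcal E)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GFF}]
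Take $\gamma=1/4$. The global semicircle law and \eqref{eq:location} give $E\to E_\alpha$. For $k\in\mathbb Z^d$, the $k$-th Fourier coefficient of the rescaled field is
\[
\rho_{k,L}\,L^{\frac{d-2}2}\,\frac1n\sum_ae^{-2\pi\ii k\cdot a/L}\varphi_{ii}(a),
\]
where $|\rho_{k,L}|\le1$ and $\rho_{k,L}\to1$ for fixed $k$. It vanishes for $k\in L\mathbb Z^d$. For the other $k$, replacing $\varphi$ by $Z$ gives a Gaussian variable of variance $|\rho_{k,L}|^2L^{-2}c_E(\hat s(2\pi k/L))$. This is bounded uniformly in $k$ by \eqref{eq:symbol}. For fixed $k$ it tends to
\[
\frac{2(2d+1)}{4-E_\alpha^2}\cdot\frac1{4\pi^2|k|^2}.
\]
The Gaussian coefficients are orthogonal for distinct $k$ modulo $L$, and independent for distinct $i$.

A fixed real linear combination of real and imaginary parts of Fourier coefficients is of the form $\varphi(f)$, with $\|f\|\lesssim L^{(d-2)/2}\le w^{1/14}$. The error in \eqref{eq:char} is then $\mathcal O(N^\varepsilon w^{-1/28})=o(1)$, so the Fourier coefficients converge jointly. By \eqref{eq:moments} with $\ell=2$, their second moments are bounded uniformly in $k$. The expected squared $H^{-t'}$ norm is thus bounded for every $t'>d/2$, which gives tightness in $H^{-t}$ for $t>t'$.
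\end{proof}

\appendix

\section{Eigenstate Thermalization (ETH)}\label{sec:ETH}

We prove Proposition~\ref{prop:ETH} by induction on the scale. The notation \eqref{eq:defpsi} is not used here. Let $\theta=N^\tau$, where $\tau>0$ is fixed and so small that $\theta^{20}\le w$. Put
\[
\eta_0=\frac1{n\theta^4},\qquad\text{so that}\qquad N\eta_0=\frac w{\theta^4}\ge\sqrt w .
\]
Call a pair of real numbers $x_1,x_2$ \emph{admissible} if they are in the bulk and $|x_1-x_2|\le C\eta_0$. Statements about admissible pairs are made for all fixed $C$ and $\kappa'$, so these constants may change in each of the finitely many steps. Let $\mathbf H(\eta)$ be the statement
\[
\|\Pi(x_1,\eta)B_a\Pi(x_2,\eta)\|_2^2\prec(N\eta)^2/w\qquad\text{for all $a$ and all admissible $x_1,x_2$.}
\]

By \eqref{eq:traceless} and \eqref{eq:symbol}, for $x$ in the bulk, $\eta_0\lesssim y\le1$ and $G=G(x+\ii y)$,
\begin{equation}\label{eq:start}
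N^{-2}\Tr(\im G\,B_a\im G\,B_a)\prec\frac1w,\qquad\|\Pi(x,y)B_a\Pi(x,y)\|_2^2\prec\frac{(Ny)^2}w .
\end{equation}
The second bound also holds for $y\ge1$, since $\|B_a\|_2^2\le N^2/w$. In particular $\mathbf H(\eta_0)$ holds.

\begin{lem}\label{lem:induction}
Let $\theta^8/N\le\eta\le\eta_0/\theta$ and assume $\mathbf H(\theta\eta)$. Let $z_1,z_2$ have admissible real parts and $\im z_1\asymp\im z_2\asymp y$, where $\eta\lesssim y\lesssim\eta_0$. Then, with $G_j=G(z_j)$,
\begin{equation}\label{eq:Q}
\fQ:=\max_aN^{-2}\Tr\big(|G_1|B_a|G_2|B_a\big)\prec\min\Big\{\frac{\theta^4}w,\ \frac1{\sqrt{Nyw}}\Big\}.
\end{equation}
Moreover, $\mathbf H(\eta)$ holds.
\end{lem}

\begin{proof}
Fix a block $c$ and write $B=B_c$.

\emph{Step 1: proof of \eqref{eq:Q}.} Let $\Pi_j=\Pi(\re z_j,y_j)$. By \eqref{eq:dyadic} and symmetry, it suffices to bound
\[
T=\frac{\|\Pi_1B\Pi_2\|_2^2}{N^2y_1y_2},\qquad y\lesssim y_1\le y_2\le2 .
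\]
Suppose that $y_2\le\eta_0$. Cover the $j$-th window by $\mathcal O(y_j/\eta)$ windows of radius $\theta\eta$. Then $\mathbf H(\theta\eta)$ gives $T\prec\theta^2/w$, which is enough because $Ny\lesssim w/\theta^4$.

Suppose that $y_2>\eta_0$. Both windows lie in one of radius $\mathcal O(y_2)$, so \eqref{eq:start} gives $T\prec y_2/(y_1w)$. On the other hand, by \eqref{eq:proj},
\[
\|\Pi_1B\Pi_2\|_2^2\le2n^2\|P_c\Pi_2P_c\|\Tr P_c\Pi_1+2\Tr\Pi_1\prec N^2y_1y_2\Big(\frac1w+\frac1{Ny_2}\Big).
\]
Hence $T\prec w^{-1}+\min\{(Ny_2)^{-1},y_2/(y_1w)\}$. The minimum is at most $\theta^4/w$, and also at most the geometric mean $(Ny_1w)^{-1/2}$. This proves \eqref{eq:Q}. By the Cauchy--Schwarz inequality, we also have $|\Tr G_1^\sharp B_aG_2^\sharp B_b|\le N^2\fQ$.

\emph{Step 2: the flow.} For $0\le t\le\eta_0$ consider
\[
\dd H_t=-\tfrac12H_t\,\dd t+\dd V_t,\quad H_0=H,\qquad\qquad\dot z_t=-\tfrac12z_t-m(z_t).
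\]
Here $V_t$ is an independent Hermitian Brownian motion with $V_1$ distributed as $H$. The terminal value of $z_t$ is prescribed in the bulk, with imaginary part between $\eta/2$ and $C\eta_0$. Each $H_t$ has the law of $H$. The point $z_t$ moves by $\mathcal O(\eta_0)$, and $y=\im z_t$ decreases at a speed of order one from an initial value of order $\eta_0$. Thus all previous bounds, including \eqref{eq:Q}, apply at each time. Along the flow $Ny\gtrsim\theta^8$ and $\Psi\lesssim1/(Ny)$.

For $G=(H_t-z_t)^{-1}$, It\^o's formula gives
\begin{equation}\label{eq:ito}
\dd G=-G\,\dd V\,G+\big(\tfrac12G+GDG\big)\dd t,\qquad D=\cS[G]-m=\av{G-m}+\Av\av{B_bG}B_a .
\end{equation}
On the block $a$, the diagonal matrix $D$ equals $\sum_bs_{ab}(w^{-1}\Tr GP_b-m)$. By \eqref{eq:in1}, $\|D\|$, $\av{G-m}$ and $\av{B_bG}$ are all $\Op(1/(Ny))$.

We use the following principle twice. Suppose that a polynomial in the resolvent entries has initial value $\Op(\zeta)$, drift $\Op(\zeta/y)$, and quadratic variation of rate $\Op(\zeta^2/y)$. Then its terminal value is $\Op(\zeta)$. This follows from the Minkowski and Burkholder--Davis--Gundy inequalities, since $\int\dd t/y\lesssim\log N$ and all our quantities are deterministically bounded by $N^C$.

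\emph{Step 3: one resolvent.} We claim that, for $z$ in the bulk with $\eta/2\le\im z\le C\eta_0$,
\begin{equation}\label{eq:one}
\av{BG(z)}\prec w^{-1/2}.
\end{equation}
At time zero this holds by \eqref{eq:traceless}. By the Cauchy--Schwarz inequality, $|\av{BG^2}|\le\fQ^{1/2}\|G\|_2\prec(\fQ N/y)^{1/2}$. Also $|\av{BGB_aG}|\le N\fQ$. So by \eqref{eq:ito} and \eqref{eq:Q}, the drift of $\av{BG}$ is stochastically dominated by
\[
\frac1{Ny}\Big(1+\sqrt{\fQ N/y}+N\fQ\Big)=\frac1y\Big(\frac1N+\sqrt{\frac\fQ{Ny}}+\fQ\Big)\prec\frac{w^{-1/2}}y .
\]
The martingale part is $-N^{-1}\Tr(\dd V\,GBG)$. Apply \eqref{eq:QV} with $X_1=|G|^{1/2}$ and $X_2=|G|^{-1/2}GBG$, for which $\|X_2\|_2^2\le N^2\fQ/y$. By \eqref{eq:dyadic}, the quadratic variation has rate $\Op(\fQ/(Ny^2))=\Op(1/(wy))$. This proves \eqref{eq:one}.

Consequently, for $z_1,z_2$ as in the lemma with $\im z_j\ge\eta$, and for any choice of adjoints,
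\begin{equation}\label{eq:onetwo}
\av{BG_1^\sharp G_2^\sharp}\prec w^{-1/2}/y .
\end{equation}
Indeed, the left side is a difference quotient of $z\mapsto\av{BG(z)}$. We use \eqref{eq:one} directly if the two points are at distance at least a small multiple of $y$, and Cauchy's formula otherwise.

\emph{Step 4: two resolvents.} Run two characteristics ending at $x_1+\ii\eta$ and $x_2+\ii\eta$, with $x_1,x_2$ admissible. Their imaginary parts are comparable at all times, and we let $y=\im z_{1,t}$. Put
\[
\mathcal X=B\im G_2\,B\ge0,\qquad Q=N^{-2}\Tr(\im G_1\,\mathcal X)\le\fQ\prec\theta^4/w .
\]
At time zero $\im G_2\lesssim\im G_1$, so $Q\prec1/w$ by \eqref{eq:start}. We apply the principle with $\zeta=1/w$. The terms that come from $\dd G_2$ alone are symmetric to those that come from $\dd G_1$ alone, so we treat only the latter.

The term $G_1/2$ in \eqref{eq:ito} contributes $Q/2$ to the drift. This is $\Op(1/(wy))$ because $y\lesssim\theta^{-4}$. The term $G_1DG_1$ contributes at most
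\[
N^{-2}\|D\|\,\|\mathcal X^{1/2}G_1\|_2\,\|G_1\mathcal X^{1/2}\|_2=\frac{\|D\|Q}y\prec\frac1{wy}.
\]
The covariation of $\im G_1$ and $\im G_2$ contributes four terms. By \eqref{eq:cov}, \eqref{eq:onetwo} and the second bound in \eqref{eq:Q}, each of them satisfies
\[
N^{-2}\Tr\big(G_2^\sharp BG_1^\sharp\,\cS[G_1^\sharp BG_2^\sharp]\big)\prec\frac1{Nwy^2}+N\fQ^2\prec\frac1{wy}.
\]
The martingale part of $\dd\im G_1$ is $-\im G_1\,\dd V\,G_1-G_1^*\,\dd V\im G_1$. Its contribution to $\dd Q$ is
\[
-2yN^{-2}\re\Tr\big(\dd V\,G_1^*\cdot G_1\mathcal XG_1^*\big).
\]
We have $\|G_1\mathcal XG_1^*\|_2\le\Tr G_1\mathcal XG_1^*=N^2Q/y$ and $\|P_aG_1^*\|^2=\|P_a\im G_1P_a\|/y\prec w/(Ny^2)$. By \eqref{eq:QV}, the rate of the quadratic variation is stochastically dominated by
\[
\frac{Q^2}{Ny^2}\prec\frac{\theta^8}{Ny}\cdot\frac1{w^2y}\lesssim\frac1{w^2y}.
\]
Hence $Q\prec1/w$ at the terminal time. Since $\Pi(x_j,\eta)\le2\eta\im G(x_j+\ii\eta)$, this gives $\mathbf H(\eta)$.
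\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ETH}]
Take $\tau\le\varepsilon/4$, so that the pairs in the proposition are admissible. Starting from $\mathbf H(\eta_0)$, apply Lemma~\ref{lem:induction} with $\eta=\eta_0/\theta,\eta_0/\theta^2,\dots$. After at most $1/\tau$ steps we reach $\theta^8\le N\eta<\theta^9$. At this scale $\Omega_x\le\eta|G(x+\ii\eta)|$, so \eqref{eq:Q} with $y=\eta$ gives
\[
\Tr(\Omega_{x_1}\beta_a\Omega_{x_2}\beta_a)\le w(N\eta)^2\fQ\prec\theta^{22}.
\]
Since $\tau$ is arbitrarily small, the proposition follows.
\end{proof}

\begin{thebibliography}{DYYY25b}

\bibitem[BC22]{BC22} L. Benigni and G. Cipolloni, \emph{Fluctuations of eigenvector overlaps and the Berry conjecture for Wigner matrices}, arXiv:2212.10694.

\bibitem[BH26]{BH26} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.

\bibitem[BL22]{BL22} L. Benigni and P. Lopatto, \emph{Fluctuations in local quantum unique ergodicity for generalized Wigner matrices}, Comm. Math. Phys. \textbf{391} (2022), 401--454.

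\bibitem[BM97]{BM97} Ya. M. Blanter and A. D. Mirlin, \emph{Correlations of eigenfunctions in disordered systems}, Phys. Rev. E \textbf{55} (1997), 6514; arXiv:cond-mat/9604139.

\bibitem[BY17]{BY17} P. Bourgade and H.-T. Yau, \emph{The eigenvector moment flow and local quantum unique ergodicity}, Comm. Math. Phys. \textbf{350} (2017), 231--278.

\bibitem[CEH23]{CEH23} G. Cipolloni, L. Erd\H{o}s, and J. Henheik, \emph{Eigenstate thermalisation at the edge for Wigner matrices}, arXiv:2309.05488.

\bibitem[CES21]{CES21} G. Cipolloni, L. Erd\H{o}s, and D. Schr\"oder, \emph{Eigenstate thermalization hypothesis for Wigner matrices}, Comm. Math. Phys. \textbf{388} (2021), 1005--1048.

\bibitem[CES22]{CES22} G. Cipolloni, L. Erd\H{o}s, and D. Schr\"oder, \emph{Normal fluctuation in quantum ergodicity for Wigner matrices}, Ann. Probab. \textbf{50} (2022), 984--1012.

\bibitem[DYYY25a]{DYYY25a} S. Dubova, K. Yang, H.-T. Yau, and J. Yin, \emph{Delocalization of two-dimensional random band matrices}, arXiv:2503.07606.

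\bibitem[DYYY25b]{DYYY25b} S. Dubova, F. Yang, H.-T. Yau, and J. Yin, \emph{Delocalization of non-mean-field random matrices in dimensions $d\ge3$}, arXiv:2507.20274.

\bibitem[ER25]{ER25} L. Erd\H{o}s and V. Riabov, \emph{The zigzag strategy for random band matrices}, arXiv:2506.06441.

\bibitem[FE95]{FE95} V. I. Fal'ko and K. B. Efetov, \emph{Statistics of prelocalized states in disordered conductors}, Phys. Rev. B \textbf{52} (1995), 17413.

\bibitem[FM91]{FM91} Y. V. Fyodorov and A. D. Mirlin, \emph{Scaling properties of localization in random band matrices: a $\sigma$-model approach}, Phys. Rev. Lett. \textbf{67} (1991), 2405--2409.

\bibitem[FM95]{FM95} Y. V. Fyodorov and A. D. Mirlin, \emph{Mesoscopic fluctuations of eigenfunctions and level-velocity distribution in disordered metals}, Phys. Rev. B \textbf{51} (1995), 13403.

\bibitem[GR26]{GR26} P. Ghosal and G. Remy, \emph{Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices}, arXiv:2611.15085.

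\bibitem[LY26]{LY26} X. Lai and F. Yang, \emph{Localization lengths for two-dimensional random band matrices: exponential lower bounds}, arXiv:2609.24426.

\bibitem[Mec08]{Mec08} E. Meckes, \emph{Linear functions on the classical matrix groups}, Trans. Amer. Math. Soc. \textbf{360} (2008), 5355--5366.

\bibitem[Mir00]{Mir00} A. D. Mirlin, \emph{Statistics of energy levels and eigenfunctions in disordered systems}, Phys. Rep. \textbf{326} (2000), 259--382.

\bibitem[MY22]{MY22} J. Marcinek and H.-T. Yau, \emph{High dimensional normality of noisy eigenvectors}, Comm. Math. Phys. \textbf{395} (2022), 1007--1096.

\bibitem[XYYY24]{XYYY24} C. Xu, F. Yang, H.-T. Yau, and J. Yin, \emph{Bulk universality and quantum unique ergodicity for random band matrices in high dimensions}, Ann. Probab. \textbf{52} (2024), 765--837.

\bibitem[YY25]{YY25} H.-T. Yau and J. Yin, \emph{Delocalization of one-dimensional random band matrices}, arXiv:2501.01718.

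\end{thebibliography}
\end{document}
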